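\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand\bR{\mathbb{R}}
\newcommand\bS{\mathbb{S}}
\newcommand\cD{\mathcal{D}}
\newcommand\cF{\mathcal{F}}
\newcommand\cH{\mathcal{H}}
\newcommand\cJ{\mathcal{J}}
\newcommand\cR{\mathcal{R}}
\newcommand\sfd{\mathsf{d}}
\newcommand\sfk{\mathsf{k}}
\newcommand\sfm{\mathsf{m}}
\newcommand\sfs{\mathsf{s}}
\newcommand\sfM{\mathsf{M}}
\newcommand\eps{\varepsilon}
\newcommand\jb[1]{\langle #1\rangle}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator*{\osc}{osc}

\begin{document}

\title[A first chaos criterion]{On strong solutions of It\^o's equations with measurable coefficients. A first chaos criterion}
\author{Claude}
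\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a uniformly nondegenerate Markov solution of It\^o's equation is strong if the mean square errors of its Euler steps of length $h$ add up to $o(h\ln(1/h))$. The diffusion coefficient is only Borel and the drift need not be a function. The rate is sharp, and for bounds uniform in the initial data the exact condition is Osgood's. An application to diffusions with nondifferentiable coefficients and distributional drift is given.
\end{abstract}

\maketitle

\section{Introduction}

Fix integers $d_1\ge d\ge1$ and $\delta\in(0,1]$. Write $\bS_\delta$ for the symmetric $d\times d$ matrices with spectrum in $[\delta,\delta^{-1}]$, and let $\sigma(t,x)$ be a Borel $d\times d_1$ matrix function on $\bR^{d+1}$ with $a:=\sigma\sigma^*\in\bS_\delta$ everywhere. Given a $d_1$-dimensional Wiener process $w_t$ relative to a filtration $\cF_t$, consider
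\begin{equation}\label{sde}
x_t=x_0+\int_0^t\sigma(s,x_s)\,dw_s+A_t .
\end{equation}
In It\^o's equation $A_t=\int_0^tb(s,x_s)\,ds$, but we also admit $A$ of unbounded variation. A solution is \emph{strong} if each $x_t$ is almost surely a function of $x_0$ and $(w_s)_{s\le t}$. Our subject is how to recognize that a given weak solution is strong.

Most answers are conditions on the coefficients. Watanabe and Yamada \cite{WY} allow $\sigma$ a modulus of continuity $\omega$ with $\int_0r\omega^{-2}(r)\,dr=\infty$. Zvonkin \cite{Z} and Veretennikov \cite{V} treat bounded Borel drifts. Integrable drifts were handled by Krylov and R\"ockner \cite{KR} in the subcritical case and by R\"ockner and Zhao \cite{RZ} in the critical case. Champagnat and Jabin \cite{CJ} combine Sobolev regularity with bounds on densities. Our starting point is Krylov's paper \cite{K} (see also \cite{Kb}), where $D\sigma$ and $b$ have small Morrey norms with exponents above 2. Following \cite{KM} and in parallel with \cite{BK}, Luo and Zhao \cite{LZ} enlarged this class, for $d_1=d$, to
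\begin{equation}\label{fb}
\int(|D\sigma|^2+|b|^2)(t,x)\varphi^2\,dx\le\eps\int|D\varphi|^2\,dx+g(t)\int\varphi^2\,dx ,
\end{equation}
with $\eps$ small and $g\in L_1$. They also showed that smallness cannot be dropped. Hess-Childs and Rowan \cite{HR} showed that strong solvability can fail for divergence-free drifts of any negative H\"older order.

A condition of another kind is due to Veretennikov and Krylov \cite{VK} and underlies \cite{K}: the solution is strong if and only if the remainders in the Wiener chaos expansions of the variables $f(x_t)$ tend to zero. Checking it requires estimates for chaoses of all orders, and this is where $D\sigma$ and $b$ enter.

We show that \emph{it is enough to look at the first chaos on short time intervals}. Suppose that $x_t$ is Markov. On each interval of length $h$ predict its increment by a linear functional of the increments of $w$, that is, make an Euler step. If the mean square errors coming from $\sigma$ and from $A$ add up to $o(h\ln(1/h))$, the solution is strong (Theorem \ref{T1}). So consistency of the Euler step suffices, and no stability has to be checked. Nothing else is asked of $\sigma$, of the drift, or of the densities. The statement is false with $O$ in place of $o$. When the errors are bounded uniformly in the initial data, the admissible rates are exactly those passing an Osgood test (Theorems \ref{T2} and \ref{T3}). The solutions of \cite{K} and \cite{LZ} pass it (Remark \ref{RLZ}).

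For an example, take $d=2$, arbitrary Borel unit vectors $e_n(t)$, and
$$
dx_t=dw_t+\sum_{n\ge1}e_n^\perp(t)\sin\big(2^ne_n(t)\cdot x_t\big)\,dt .
$$
The drift is a distribution and not a function, and it lies just below the regularity at which the theorems quoted above apply. Theorem \ref{T4} gives a strong solution from every point. That theorem also covers diffusion coefficients that are neither continuous nor weakly differentiable.

The proof bounds $E\ln(1+|x_t-y_t|^2/h)$ for two solutions, a quantity familiar from \cite{CD} and \cite{CJ}. The obstacle is the first order contribution of the drift. We sum it by parts against the joint law of $x_t$ and a noisy record of $x_t-y_t$, and pay for the regularity of this law with the conditional entropy of the record. Identities relating Fisher information to Lyapunov exponents appear in \cite{BBP} and are used in \cite{LZ} to prove instability. Here an inequality of this type is used in the opposite direction, and without a linearized flow. We also borrow the freezing of coefficients on a last short interval from \cite{FP} and the entropy method from \cite{N}.

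Finally, some notation. We write $\jb z=(1+|z|^2)^{1/2}$, $B_r(x)$ for open balls, $B_r=B_r(0)$, and $cB$ for the concentric dilate of a ball or cube. A cylinder of radius $R$ is a set $[t,t+R^2)\times B_R(x)$. Norms of matrices are Euclidean. Constants $N$ depend only on $d,d_1,\delta$ and on the arguments shown.

\section{Setting and main results}

\begin{definition}
A \emph{Markov solution} is a continuous adapted process $x_t$ for which there is a probability kernel $P(s,x,t,dy)$, Borel in $(s,x,t)$, such that $P(s,x_s,t,\cdot)$ is the conditional law of $x_t$ given $\cF_s$ whenever $s\le t$. The process $A$ is then \emph{defined} by \eqref{sde}. Two Markov solutions form a \emph{pair} if they share $\cF_t$, $w$, $\sigma$, and the kernel.
\end{definition}

Put $\sigma_t=\sigma(t,x_t)$. With $t'=s\vee(t-h)$ define the \emph{defects}
$$
\cR_s(h,T)=E\Big[\int_s^{s+T}\Big(|\sigma_t-E(\sigma_t\mid\cF_{t'})|^2+\frac{|A_t-A_{t'}|^2}{h}\Big)dt\Bigm|\cF_s\Big]
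$$
and $\cR(h,T)=E\cR_0(h,T)$.

\begin{remark}
The integral $\int_{t'}^tE(\sigma_u\mid\cF_{t'})\,dw_u$ is the first chaos of $\int_{t'}^t\sigma_u\,dw_u$ given $\cF_{t'}$. Hence, for $s=0$, the sum of the Euler errors, averaged over the position of the grid, is
$$
h^{-1}\int_0^TE\Big|x_t-x_{t'}-\int_{t'}^tE(\sigma_u\mid\cF_{t'})\,dw_u\Big|^2dt\le2\cR(h,T).
$$
If $A=0$, the left side is at least $\frac12\cR(h/2,T-h/2)$. For Lipschitz $\sigma$ and bounded $b$ the defect is $O(h)$.
\end{remark}

\begin{theorem}\label{T1}
A Markov solution such that
\begin{equation}\label{main}
\cR(h,T)=o\big(h\ln(1/h)\big)\quad\text{as }h\downarrow0
\end{equation}
is strong on $[0,T]$. If both members of a pair satisfy \eqref{main} and $x_0=y_0$, they coincide on $[0,T]$ (a.s.).
\end{theorem}

A \emph{gauge} is a nonincreasing $\psi:(0,1]\to(0,\infty)$ for which $h^{1/4}\psi(h)$ is nondecreasing. It is an \emph{Osgood gauge} if $\int_0^1(h\psi(h))^{-1}\,dh=\infty$. Constants and $\ln(e^4/h)$ are Osgood gauges.

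\begin{theorem}\label{T2}
There is $\kappa_0=\kappa_0(d,d_1,\delta)>0$ with the following property. Both assertions of Theorem \ref{T1} hold on $[0,\infty)$ if \eqref{main} is replaced by the requirement that, for some Osgood gauge $\psi$ and $h_0,T_0\in(0,1)$,
\begin{equation}\label{osg}
\cR_s(h,T)\le h\big(\kappa_0\ln(1/h)+T\psi(h)\big)\quad\text{(a.s.)}
\end{equation}
for all $s\ge0$, $h\le h_0$, $T\le T_0$.
\end{theorem}

\begin{theorem}[sharpness]\label{T3}
Let $d\ge3$ and $d_1=d(2d+1)$. For each of the following properties there is a uniformly nondegenerate equation with $b=0$ and $x_0=0$ that has no strong solution, although it has a weak solution, unique in law and Markov, with that property.

(i) $\cR_s(h,1)\le Nh\ln(1/h)$ for all $s$ and $h\le1/2$.

(ii) $\cR_s(h,T)\le hT\psi(h)$ for all $s,T$ and $h\le1$, where $\psi$ is any prescribed gauge that is not an Osgood gauge.
\end{theorem}

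For the application let $\sfs(t,x)$ be Borel and skew-symmetric with $|\sfs|\le\delta^{-1}$, and set $m=a+\sfs$. Let $p(s,x,t,y)$ be the fundamental solution of $\partial_s+\frac12D_i(m^{ij}D_j)$. By \cite{N} and \cite{A}, it is the locally uniform limit of the fundamental solutions for mollified $m$, and with $\tau=t-s$
\begin{equation}\label{aron}
N^{-1}\tau^{-d/2}e^{-N|x-y|^2/\tau}\le p(s,x,t,y)\le N\tau^{-d/2}e^{-|x-y|^2/(N\tau)} .
\end{equation}
The corresponding drift is the distribution $b^j=\frac12D_im^{ij}$. As is customary for such operators, by a solution of \eqref{sde} with this drift we mean a Markov solution with transition density $p$ whose $A$ has zero energy:
$h^{-1}\int_0^TE|A_{t+h}-A_t|^2\,dt\to0$ as $h\downarrow0$ for each $T$.

\begin{theorem}\label{T4}
Put $\Theta=(\sigma,\sfs)$ and $\Delta_v\Theta(t,x)=\Theta(t,x+v)-\Theta(t,x)$. There is $\eps_0=\eps_0(d,d_1,\delta)>0$ such that \eqref{sde} with this drift has a strong solution, and pathwise uniqueness holds, in either of the following cases.

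(i) The starting point is any point of $\bR^d$ and, for some Osgood gauge $\psi$,
\begin{equation}\label{mod}
\frac1{|C|}\int_C|\Delta_v\Theta|^2\,dxdt\le|v|^2\big(\eps_0R^{-2}+\psi(|v|^2)\big)
\end{equation}
whenever $0<|v|\le R\le1$ and $C$ is a cylinder of radius $R$.

(ii) The density of $x_0$ is at most a constant times $e^{-|x|}$ and, for each $T$,
$$
\int_0^T\!\!\int|\Delta_v\Theta|^2e^{-|x|}\,dxdt=o\big(|v|^2\ln(1/|v|)\big)\quad\text{as }v\to0 .
$$
\end{theorem}

These four theorems are proved in Section \ref{S6}. The positive ones rest on the following estimate, in which the time step has been scaled to 1. It is proved in Section \ref{S5}.

\begin{theorem}\label{key}
For each $\theta\in(0,1)$ there are $\kappa\in(0,1]$ and $\ell_0\ge1$, depending only on $\theta,d,d_1,\delta$, with the following property. Let $\ell\ge\ell_0$ and $3\le T\le e^\ell$. Let $x_t,y_t$ be a pair such that $x_0,y_0$ lie in a fixed ball of radius 1 and both defects satisfy
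\begin{equation}\label{hyp}
\cR(h,T)\le\kappa\ell h^{3/4},\qquad h\le2 .
\end{equation}
Then $P(\sup_{t\le T}|x_t-y_t|\ge e^{\ell/5})\le\theta$.
\end{theorem}

\begin{remark}
With $\eps_0=0$, \eqref{mod} is the condition of \cite{WY} with the modulus of continuity measured in mean square.

It holds if $D\Theta$ has a small parabolic Morrey norm with exponent exactly 2. For $d=2$ this includes all time independent $\Theta$ with $D\Theta\in L_2$.

It also holds if $\Theta(t,\cdot)$ is bounded in the Zygmund class, as in the example in the introduction. Indeed, the Littlewood--Paley blocks with frequencies below $1/R$ contribute at most $C|v|\ln(2/R)$ to $\Delta_v\Theta$, and those above $1/|v|$ at most $C|v|$. The others contribute $C|v|$ each and are almost orthogonal at the scale $R$. So one can take $\psi=C\ln(e^4/h)$. Thus divergence-free drifts with a Zygmund stream matrix give strong solutions, while by \cite{HR} no negative H\"older order is sufficient.

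Case (ii) concerns almost every starting point and has no scale invariant restriction at all.
\end{remark}

\begin{remark}\label{RLZ}
Let $d\ge2$ and let \eqref{fb} hold with small $\eps$. This includes the assumptions of \cite{K}. We check \eqref{osg}, with $\psi=1$, for the Markov solutions obtained in \cite{K} and \cite{LZ} as limits of solutions with smooth coefficients.

Take smooth coefficients, $s=0$, and $T_0$ so small that the integral of $g$ over any interval of length $T_0$ is at most 1. By Section 2 of \cite{LZ}, $E|x_t-x_0|^q\le N(q)t^{q/2}$ for all $q\ge1$. Multiply the forward equation for the density $\rho_t$ by $\rho^{2d-1}$ and by $\ln\rho$, absorb the lower order terms by \eqref{fb}, and use Nash's inequality. This gives
$$
\|\rho_t\|_{L_{2d}}\le Nt^{1/4-d/2},\qquad\int_h^{T_0}\|D\sqrt{\rho_t}\|_{L_2}^2\,dt\le N\ln(2/h).
$$
Apply the moment and $L_{2d}$ bounds to the process restarted at $(t-h,x)$, and the Sobolev--Poincar\'e inequality to the balls $B_{j\sqrt h}(x)$, $j\ge1$. It follows that the conditional mean square distance from $\sigma_t$ to the average of $\sigma(t,\cdot)$ over $B_{\sqrt h}(x)$ is at most
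$$
Nh\int|D\sigma(t,x+\sqrt h\,v)|^2\jb v^{-d-1}\,dv .
$$
Now \eqref{fb}, with $\varphi$ a translate of $\sqrt\rho$, yields $\cR_0(h,T_0)\le Nh(1+\eps\ln(1/h))$. The density bound allows the passage to the limit.
\end{remark}

\begin{remark}
Theorems \ref{T1} and \ref{T2} take a weak Markov solution as given. If It\^o's equation is also unique in law, they yield pathwise uniqueness among all solutions, since strong existence and uniqueness in law imply pathwise uniqueness \cite{Ch}. They do not give the regularity of flows obtained in \cite{LZ}. They are sharp as conditions on the defect, but they are not necessary for an individual equation, as one-dimensional equations with H\"older $\sigma$ show \cite{YW}.
\end{remark}

\section{Auxiliary results}

Until the end of Section \ref{S5} we work in the setting of Theorem \ref{key}, with $\kappa\le1\le\ell$. Further restrictions on $\kappa$ and $\ell$ are stated when they are needed. We may assume that $x_0,y_0\in B_1$. Adjoin an independent fair coin to $\cF_0$ and interchange $x$ and $y$ according to its outcome. This preserves the hypotheses and makes $(x,y,w)$ and $(y,x,w)$ equal in law. Let $z_t=x_t-y_t$ and let $\mu_t$ be the law of $x_t$. Negative times are replaced by zero.

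We use the Hellinger distance $H(\mu,\nu)=\|\sqrt{d\mu}-\sqrt{d\nu}\|_{L_2}$. It dominates the total variation distance, does not increase under Markov kernels, and is weakly lower semicontinuous. Its square is jointly convex, and
\begin{equation}\label{hel}
\|f\|_{L_2(\mu)}\le\|f\|_{L_2(\nu)}+H(\mu,\nu)\sup|f| .
\end{equation}

\begin{lemma}\label{Losc}
For nonoverlapping unit intervals $I_k\subset[0,T]$ we have $\sum_kE(\osc_{I_k}A)^2\le N\kappa\ell$. In particular, $E\sup_{t\le T}(|A_t|^2+|x_t|^2)\le Ne^{2\ell}$.
\end{lemma}

Proof. By the Sobolev embedding, $(\osc_{I_k}A)^2$ is at most $N$ times the integral of $|A_t-A_s|^2|t-s|^{-5/2}$ over $I_k^2$. So the sum is at most $N\int_0^1h^{-3/2}\cR(h,T)\,dh\le N\kappa\ell$. \qed

\begin{lemma}\label{Lov}
There are Gaussian measures $G(s,x,t)$, Borel in $(s,x,t)$, with mean $x$ and covariance in $(t-s)\bS_\delta$, such that
$\eta_{s,t}(x):=H(P(s,x,t,\cdot),G(s,x,t))$ satisfies
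\begin{equation}\label{eta}
\int_h^TE\eta^2_{t-h,t}(x_{t-h})\,dt\le N\kappa\ell h^{3/4},\qquad h\le2 .
\end{equation}
Furthermore, let $L\ge1$, $s<t$, and let $f,\bar f$ be Borel maps from $\bR^d$ to the unit ball of a separable Hilbert space. Then
\begin{equation}\label{haj}
|f(x)-f(x')|\le g(x)+g(x')
\end{equation}
whenever $|x-x'|\le L\sqrt{t-s}$, where
$$
g(x)=2\wedge N(L)\Big(\int|f(x)-\bar f(y)|^2P(s,x,t,dy)+\eta_{s,t}^2(x)\Big)^{1/2}.
$$
\end{lemma}

Proof. Let $\bar\sigma_{s,u}(x)$ be a Borel choice of a point nearest to $\int\sigma(u,y)P(s,x,u,dy)$ in the compact set $\{\varsigma:\varsigma\varsigma^*\in\bS_\delta\}$. Then
$|\sigma_u-\bar\sigma_{s,u}(x_s)|\le2|\sigma_u-E(\sigma_u\mid\cF_s)|$.
Let $G(s,x,t)$ be the law of $x+\int_s^t\bar\sigma_{s,u}(x)\,dw_u$. Put
$$
h_j=2^{-j}h,\quad s_j=t-h_j,\quad\xi_j=x_{s_j}+\int_{s_j}^t\bar\sigma_{s_j,u}(x_{s_j})\,dw_u .
$$
Then $\xi_j\to x_t$ in probability. Since the mean conditional variance increases with the time lag, $\int_h^TE|x_t-\xi_j|^2\,dt\le Nh_j\cR(h_j,T)$.

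Given $\cF_{s_{j+1}}$, the vectors $\xi_j,\xi_{j+1}$ are Gaussian with covariances in $h_{j+1}\bS_\delta$. Let $e^2=E(|\xi_j-\xi_{j+1}|^2\mid\cF_{s_{j+1}})$. Their means differ by at most $e$ and their covariances by at most $Ne\sqrt{h_j}$. Hence the squared Hellinger distance of the two conditional laws is at most $Ne^2/h_j$. By convexity and lower semicontinuity,
$$
\eta_{t-h,t}(x_{t-h})\le N\sum_{j\ge0}\big(h_j^{-1}E(|\xi_j-\xi_{j+1}|^2\mid\cF_{t-h})\big)^{1/2}.
$$
Minkowski's inequality and \eqref{hyp} give \eqref{eta}.

Next, $G(s,x,t)\wedge G(s,x',t)$ has mass at least $3c$, where $c=1/N(L)$. If $\eta_{s,t}\le c$ at both points, then $P(s,x,t,\cdot)\wedge P(s,x',t,\cdot)$ has mass at least $c$. Integrating $|f(x)-f(x')|\le|f(x)-\bar f(y)|+|f(x')-\bar f(y)|$ against this measure gives \eqref{haj}. Otherwise $g=2$ at one of the points. \qed

If $|f|\le1$, $\phi\ge0$, and \eqref{haj} holds at $x,x'$, then
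\begin{equation}\label{prod}
|f\phi(x)-f\phi(x')|\le g\phi(x)+g\phi(x')+|\phi(x)-\phi(x')| .
\end{equation}
For a Hilbert space valued $F\in L_{2,{\rm loc}}$ set
$$
F^\sharp(x)=\Big(\int_{B_1(x)}|F(x)-F(x')|^2\,dx'\Big)^{1/2},\qquad\cD(F)=\int(F^\sharp)^2\,dx .
$$

\begin{lemma}\label{Lhaj}
We have $\int|F(x+v)-F(x)|^2\,dx\le N\jb v^2\cD(F)$. If $B$ is a ball or $\bR^d$, there is a function $\sfM$ with $\int_B\sfM^2\le N\int_{5B}(F^\sharp)^2$ and
$$
|F(x)-F(y)|\le\jb{x-y}\big(\sfM(x)+\sfM(y)\big),\qquad x,y\in B .
$$
\end{lemma}

Proof. Fix, here and below, a probability density $\chi\in C_0^\infty(B_1)$. For $\bar F=F*\chi$ we have $|F-\bar F|+|D\bar F|\le NF^\sharp$, which gives the first assertion. For the second, use the classical bound of $|\bar F(x)-\bar F(y)|/|x-y|$ by the maximal functions of $|D\bar F|$ at $x$ and $y$ over radii at most $2|x-y|$ (see \cite{H}). Let $\sfM$ be $N$ times the sum of $F^\sharp$ and the maximal function of $F^\sharp I_{5B}$. \qed

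\section{Estimates of the densities and of the increments of $z_t$}

Let $K$ be the probability density proportional to $e^{-\jb x}$ and let $K_r=r^{-d}K(\cdot/r)$. For $r\in(0,1]$ and $h=r^2$ put
$$
b_t=\frac{A_t-A_{t-h}}h,\quad\tilde x_t=x_0+\int_0^t\sigma_s\,dw_s+\int_0^tb_s\,ds,\quad u_t(y)=u^r_t(y)=EK_r(y-\tilde x_t).
$$
Since $x_t-\tilde x_t=h^{-1}\int_0^h(A_t-A_{t-s})\,ds$, assumption \eqref{hyp} gives
\begin{equation}\label{til}
\int_0^TE|b_t|^2\,dt\le\kappa\ell r^{-1/2},\qquad r^{-2}\int_0^TE|x_t-\tilde x_t|^2\,dt\le\kappa\ell r^{3/2}.
\end{equation}
For families of measures let $\sfd^2(\mu,\nu)=\int_0^TH^2(\mu_t,\nu_t)\,dt$. Let $\mu^v_t$ be the law of $x_t+v$ and $W(r)=\sup_{|v|\le r}\sfd(\mu,\mu^v)$. Note that $W(nr)\le nW(r)$ for integers $n\ge1$.

\begin{lemma}\label{Lpde}
For any $\eps>0$ and $r\in(0,1]$ there are a smooth $\bS_\delta$-valued $c(t,y)$ with bounded derivatives and a vector field $J$ such that $\partial_tu=\frac12\Div(cDu)+\Div J$ and
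\begin{equation}\label{J}
\int_0^T\!\!\int\frac{|J|^2}{u}\,dydt\le\eps r^{-2}W^2(r)+N(\eps)\kappa\ell r^{-1/2}+N .
\end{equation}
\end{lemma}

Proof. Let $a_t=\sigma_t\sigma_t^*$. By It\^o's formula the equation holds for any $c$ with
$$
J=\tfrac12E\big[(a_t-c(t,y))DK_r(y-\tilde x_t)\big]-E\big[b_tK_r(y-\tilde x_t)\big].
$$
Let $\xi$ be an independent vector with density $K$. In view of $|DK_r|\le K_r/r$, the Cauchy--Schwarz inequality, and \eqref{til}, it suffices to find $c$ such that
\begin{equation}\label{cc}
\int_0^TE|a_t-c(t,\tilde x_t+r\xi)|^2\,dt\le\eps W^2(r)+N(\eps)\kappa\ell r^{3/2}+Nr^2 .
\end{equation}
A Borel $c$ will do, because we can mollify it afterwards. The times $t\le h$ contribute $Nr^2$.

For $t>h$ let $f(x)=\int a(t,y)P(t-h,x,t,dy)$ and $X=x_{t-h}$. Let $\|\cdot\|$ be the norm in $L_2((h,T)\times\Omega)$. Then $\|a_t-f(X)\|^2\le N\kappa\ell r^{3/2}$. The conditional law of $\tilde x_t+r\xi$ given $\cF_{t-h}$ is within Hellinger distance
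$$
\eta_{t-h,t}(X)+Nr^{-1}E(|x_t-\tilde x_t|^2\mid\cF_{t-h})^{1/2}
$$
of $G(t-h,X,t)*K_r$, whose density is at most $Nr^{-d}e^{-|y-X|/r}$. By \eqref{hel}, \eqref{eta}, and \eqref{til}, the left side of \eqref{cc} is at most
\begin{equation}\label{cc2}
Nr^2+N\kappa\ell r^{3/2}+N\int e^{-|v|}\|f(X)-c(t,X+rv)\|^2\,dv .
\end{equation}

Take $L\ge1$. By Lemma \ref{Lov}, inequality \eqref{haj} holds for $|x-x'|\le3\sqrt dLr$, with $g\le N$ and $\|g(X)\|^2\le N(L)\kappa\ell r^{3/2}$. Partition $\bR^d$ into cubes $Q$ of side $Lr$. On $Q$ let $c$ be the $\mu_{t-h}$-average of $f$ over $3Q$, and let $g_Q$ be the same average of $g$. If $\mu_{t-h}(3Q)=0$, take the unit matrix and $g_Q=N$. Then $g_1=g+\sum_Qg_QI_{3Q}$ satisfies $g_1\le N$, $\|g_1(X)\|\le N\|g(X)\|$, and
$$
|f(x)-c(t,y)|\le g_1(x)\quad\text{if }|x-y|\le Lr .
$$
This handles $|v|\le L$ in \eqref{cc2}. For $|v|>L$ and $n=\lceil|v|\rceil$ it gives
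$|f(x)-c(t,x+rv)|\le2\sum_{i=0}^ng_1(x+irv/n)$. Hence, by \eqref{hel},
$$
\|f(X)-c(t,X+rv)\|\le N|v|\,\|g_1(X)\|+N|v|^2W(r),
$$
with $N$ independent of $L$. Choosing $L$ so that $\int_{|v|>L}|v|^4e^{-|v|}\,dv$ is small enough, we get \eqref{cc}. \qed

Let $\gamma$ solve $\partial_t\gamma=\frac12\Div(cD\gamma)$, with $\gamma_0=1$ or $\gamma_0=\jb y^{\alpha-d}$, where $0<\alpha\le1/2$. Put $l=\ln(u/\gamma)$ and $\cH_t=\int u_tl_t\,dy$. Then
$$
\cH_t'=-\tfrac12\int u\,cDl\cdot Dl\,dy-\int J\cdot Dl\,dy .
$$
The integrations by parts are legitimate. Indeed, $|D\ln u|\le1/r$, the derivatives of $\gamma$ are bounded on $[0,T]$ by a multiple of $\gamma$ (by \eqref{aron} and the Schauder estimates), and $\tilde x_t$ has bounded second moments. Therefore
\begin{equation}\label{ent}
\int_0^T\!\!\int\gamma\big|D\sqrt{u/\gamma}\big|^2\,dydt\le N\Big(\cH_0-\cH_T+N\int_0^T\!\!\int\frac{|J|^2}u\,dydt\Big).
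\end{equation}
Here $\cH_0\le N+d\ln(1/r)$. By Jensen's inequality and Lemma \ref{Losc}, for any $q>0$,
\begin{equation}\label{entT}
-\cH_T\le\ln\int\gamma_T\jb y^{-q}\,dy+\frac q2\ln\int\jb y^2u_T\,dy\le\ln\int\gamma_T\jb y^{-q}\,dy+Nq\ell .
\end{equation}

\begin{lemma}\label{Lden}
For $r\le1$ we have $W(r)+\sfd(\mu,u^r)\le N\sqrt\ell\,r^{3/4}$. In particular, $\mu_t$ has a density $\rho_t$ for almost every $t\le T$, and $\int_0^T\cD(\sqrt{\rho_t})\,dt\le N\ell$.
\end{lemma}

Proof. Let $\Phi^2(r)=\int_0^T\!\int|D\sqrt{u^r}|^2\,dydt$. With $\gamma=1$ and $q=d+1$, estimates \eqref{J}, \eqref{ent}, and \eqref{entT} give
$$
r\Phi(r)\le N\sqrt\eps\,W(r)+N(\eps)\sqrt\ell\,r^{3/4}.
$$
Translating $u^r$ by $v$ moves it by at most $|v|\Phi(r)$ in the metric $\sfd$. By \eqref{til}, $\sfd(u^r,\mu*K_r)\le N\sqrt\ell\,r^{3/4}$. So, by convexity,
$$
\sfd(\mu*K_r,\mu*K_r*K_{r'})\le Nr'\Phi(r)+N\sqrt\ell\,r^{3/4}.
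$$
Compare both $\mu*K_r$ and $\mu*K_{r/2}$ with $\mu*K_r*K_{r/2}$, sum over the scales $2^{-j}r$, and use lower semicontinuity. Since also $W(r)\le2\sfd(\mu,u^r)+r\Phi(r)$, we obtain
\begin{equation}\label{it}
W(r)+\sfd(\mu,u^r)\le N\sqrt\eps\sum_{j\ge0}W(2^{-j}r)+N(\eps)\sqrt\ell\,r^{3/4}.
\end{equation}

To absorb the sum we need a crude bound. By \eqref{eta} with $h=r$, for $t>r$ the measure $\mu_t$ is close to a mixture of Gaussians with covariances in $r\bS_\delta$. Such a mixture moves by at most $N|v|/\sqrt r$ under translation by $v$. Hence $W(r)\le N(T,\ell)r^{3/8}$, and $S:=\sup_{j\ge0}2^{j/4}W(2^{-j}r)$ is finite.

Applying \eqref{it} at every scale $2^{-j}r$ we get $S\le N\sqrt\eps\,S+N(\eps)\sqrt\ell\,r^{3/4}$. Fix $\eps$ with $N\sqrt\eps\le1/2$ and return to \eqref{it}. This proves the first assertion. Finally, the singular part of $\mu_t$ has mass at most $H^2(\mu_t,u^r_t)$, and $\int_0^T\cD(\sqrt{\rho_t})\,dt\le NW^2(1)$. \qed

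The constant in Lemma \ref{Lden} is not small, even for the Wiener process. In the next lemma, a kind of Poincar\'e inequality, we gain a small constant by using a nonconstant $\gamma$.

\begin{lemma}\label{Lpoi}
Let $\theta\in(0,1)$. If $\kappa$ is small and $\ell$ is large, depending only on $\theta,d,d_1,\delta$, there is $\pi(t)\ge0$ with $\int_0^T\pi\,dt\le\theta\ell$ such that, for almost every $t\le T$,
$$
E\frac{|f(x_t)-f(y_t)|^2}{\jb{z_t}^2}\le N(\theta)Eg^2(x_t)+\pi(t)
$$
for all Borel $f,g$ such that $|f|\le1$ and \eqref{haj} holds when $|x-x'|\le1$.
\end{lemma}

Proof. Take $\gamma_0=\jb y^{\alpha-d}$. Put $R=\sqrt{1+t}$ and $\sfm=R^{-\alpha}\int_{B_R}\gamma_0\,dy$, so that $\sfm\le N/\alpha$. Split $\gamma_0$ into its parts inside and outside $B_R$ and use \eqref{aron} for the matrix $c$. With $Y=|y|/R$ this gives
$$
N_1^{-1}\big(\jb Y^{\alpha-d}+\sfm e^{-N_1Y^2}\big)\le R^{d-\alpha}\gamma_t(y)\le N_1\big(\jb Y^{\alpha-d}+\sfm e^{-Y^2/N_1}\big),
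$$
where $N_1=N_1(d,\delta)\ge1$. The sum on the left is at least the geometric mean of its two terms with weights $1-\nu$ and $\nu:=1/(4N_1^2)$. Therefore, for $L\ge1$ and any ball $B$ of radius $2LR$,
\begin{equation}\label{ratio}
\sup_{6B}\gamma_t\le N(L)\alpha^{\nu-1}\inf_{6B}\gamma_t .
\end{equation}
Also $\gamma_T\le N\alpha^{-1}\jb y^{\alpha-d}$. Use \eqref{entT} with $q=2\alpha$, together with \eqref{ent}, \eqref{J}, and Lemma \ref{Lden}. For
$\pi_1(t):=H^2(\mu_t,u_t)+\int\gamma|D\sqrt{u/\gamma}|^2\,dy$ we get
\begin{equation}\label{pi1}
\int_0^T\pi_1\,dt\le N\ell\big(r^{3/2}+\alpha+\eps r^{-1/2}+N(\eps)\kappa r^{-1/2}\big)+N(\alpha,r).
\end{equation}

Fix $t$ for which $\rho_t$ exists. Choose balls $B$ of radius $2LR$ so that any two points at distance at most $LR$ lie in one of them, and so that the balls $6B$ have overlap at most $N$. Let $\phi=\sqrt{\rho_t/\gamma_t}$ and $F=(f\phi,\phi)$. By Lemma \ref{Lhaj}, for $x,y\in B$,
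$$
|f(x)-f(y)|\big(\phi(x)\vee\phi(y)\big)\le2|F(x)-F(y)|\le2\jb{x-y}\big(\sfM(x)+\sfM(y)\big),
$$
and by \eqref{prod}
$$
\int_B\sfM^2\,dx\le N\int_{6B}\Big(g^2\phi^2+\big|\phi-\sqrt{u/\gamma}\big|^2+\big|D\sqrt{u/\gamma}\big|^2\Big)dx .
$$
Both $x_t$ and $y_t$ have density $\phi^2\gamma_t$. Hence the event $|z_t|\le LR$ contributes to the expectation in the lemma at most
$$
N\sum_B\int_B\sfM^2\gamma_t\,dx\le N(L)\alpha^{\nu-1}\big(Eg^2(x_t)+\pi_1(t)\big),
$$
where we used \eqref{ratio}. The complementary event contributes at most $4L^{-2}(1+t)^{-1}$. Set $\pi=4L^{-2}(1+t)^{-1}+N(L)\alpha^{\nu-1}\pi_1$. By \eqref{pi1} and $\nu>0$, we achieve $\int_0^T\pi\,dt\le\theta\ell$ by choosing $L,\alpha,r,\eps,\kappa,\ell$ in this order. \qed

For $s\le T-1$ let $\Delta_sz=z_{s+1}-z_s$ and
$$
\mathsf q_s=\frac{|\Delta_sz|^2}{\jb{z_s}^2}+\jb{z_s}^2I_{|\Delta_sz|\ge\jb{z_s}/2},\quad Q(s)=E\mathsf q_s,\quad\mathsf B(s)=E|A_{s+1}-A_s|^2 .
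$$

\begin{lemma}\label{LQ}
Let $\theta\in(0,1)$. If $\kappa$ is small and $\ell$ is large, depending only on $\theta,d,d_1,\delta$, then $\int_0^{T-1}Q(s)\,ds\le\theta\ell$.
\end{lemma}

Proof. Let $\Sigma_s=\int_s^{s+1}|\sigma(t,x_t)-\sigma(t,y_t)|^2\,dt$, which is at most $N$. The second and fourth conditional moments of the martingale part of $\Delta_sz$ are at most $NE(\Sigma_s\mid\cF_s)$. For the indicator in $\mathsf q_s$ use Chebyshev's inequality, with the fourth power for the martingale part and the square for the rest. This gives
$$
Q(s)\le NE\big(\Sigma_s\jb{z_s}^{-2}\big)+N\mathsf B(s),\qquad\int_0^{T-1}\mathsf B\,ds\le\kappa\ell .
$$

For $s\ge1$ put $I(s)=E(\Sigma_s\jb{z_{s-1}}^{-2})$. For $t\in[s,s+1]$ replace $\sigma(t,x_t)$ and $\sigma(t,y_t)$ by $f(x_{s-1})$ and $f(y_{s-1})$, where $f(x)=\int\sigma(t,y)P(s-1,x,t,dy)$. The time lag is in $[1,2]$, so the integrated error is at most $N\kappa\ell$. Apply Lemma \ref{Lov} to $f/N$, and then Lemma \ref{Lpoi} with a parameter $\theta_1$. We get
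$$
\int_1^{T-1}I(s)\,ds\le N(\theta_1)\kappa\ell+N\theta_1\ell .
$$

If $\jb{z_{s-1}}>L\jb{z_s}$ with $L\ge2$, then $|\Delta_{s-1}z|\ge\jb{z_{s-1}}/2$ and hence $\mathsf q_{s-1}\ge L^2$. Therefore
$$
Q(s)\le NL^2I(s)+N\mathsf B(s)+NL^{-2}Q(s-1),\qquad s\ge1 .
$$
Fix $L$ with $NL^{-2}\le1/2$ and integrate. We find $\int_0^{T-1}Q\,ds\le N+N(\theta_1)\kappa\ell+N\theta_1\ell$, which proves the lemma. \qed

\section{An entropy estimate and the proof of Theorem \ref{key}}\label{S5}

Points of $\bR^{1+d}$ are written $\lambda=(\lambda^0,\lambda')$ or $\zeta=(\zeta^0,\zeta')$. Define
$$
\Lambda(z)=\big(\ln\jb z,\;z/\jb z\big),\qquad\sfk(\zeta)=2^{-d-1}\exp\Big(-\sum_{i=0}^d|\zeta^i|\Big).
$$
We have $|D^j\Lambda|\le N\jb z^{-j}$ for $j=1,2$. If $\lambda=\Lambda(z)$, then $z=e^{\lambda^0}\lambda'$ and $D\Lambda(z)=e^{-\lambda^0}\Pi(\lambda')$, where $\Pi$ is a matrix polynomial. The density $\sfk$ is the fundamental solution of $\mathcal A=\prod_{i=0}^d(1-D_i^2)$.

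If $q=\sfk*\nu$ for a nonzero finite positive measure $\nu$, then $|D\ln q|\le N$. Set $V[q]=\sfk*D\ln q$ and $V[0]=0$. Clearly $V[cq]=V[q]$ for $c>0$. The function $V[q]$ is bounded by $N$, and so are its Sobolev derivatives of order at most two in each variable. Furthermore,
\begin{equation}\label{stab}
|V[q]-V[q']|^2(\lambda)\le N\int\sfk(\zeta-\lambda)\frac{(\sqrt q-\sqrt{q'})^2}{q\vee q'}(\zeta)\,d\zeta .
\end{equation}
This is trivial if $q$ or $q'$ vanishes. Otherwise $l=\ln(q/q')$ has Lipschitz constant at most $N$, and the fraction is comparable to $l^2\wedge1$. If $|l(\lambda)|>1$, the integral is at least $1/N$. If $|l(\lambda)|\le1$, then $|l(\zeta)|\le N\jb{\zeta-\lambda}(|l(\zeta)|\wedge1)$. In that case \eqref{stab} follows from $V[q]-V[q']=D\sfk*l$ and the Cauchy--Schwarz inequality.

The next lemma is the summation by parts mentioned in the introduction. No regularity of $\beta$ is involved.

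\begin{lemma}\label{Lparts}
Let $x,y$ be random vectors with density $\rho$, and let $\Gamma$ be an event such that $(x,y,I_\Gamma)$ and $(y,x,I_\Gamma)$ have the same law. Put $z=x-y$, $\lambda=\Lambda(z)$,
$$
q(x,\zeta)=E\big(I_\Gamma\sfk(\zeta-\lambda)\mid x\big),\quad p=\rho q,\quad\cJ=\int\cD\big(\sqrt{p(\cdot,\zeta)}\big)\,d\zeta .
$$
Let $V(x,\cdot)$ be either $V[q(x,\cdot)]$ or a constant unit vector. Then, for any Borel $\beta:\bR^d\to\bR^d$ with $E|\beta(x)|^2<\infty$,
$$
\big|EI_\Gamma V(x,\lambda)\cdot D\Lambda(z)(\beta(x)-\beta(y))\big|\le N\big(\cJ\,E|\beta(x)|^2\big)^{1/2}.
$$
\end{lemma}

Proof. We define $q$ through a regular conditional distribution. By symmetry,
$$
E\big(I_\Gamma\sfk(\zeta-\lambda);\,y\in dx\big)=p^*(x,\zeta)\,dx,\qquad p^*(x,\zeta):=p(x,\zeta^0,-\zeta').
$$
Since $|\Lambda(z)-\Lambda(-z)|\le2$, we have $p^*\le Np$.

\emph{Step 1.} Apply \eqref{stab} to $p(x,\cdot)$ and $p(y,\cdot)$, and Lemma \ref{Lhaj} to $\sqrt{p(\cdot,\zeta)}$ for each $\zeta$. This yields
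$$
EI_\Gamma\frac{|V(x,\lambda)-V(y,\lambda)|^2}{\jb z^2}\le NEI_\Gamma\int\sfk(\zeta-\lambda)\Big(\frac{\sfM^2}p(x,\zeta)+\frac{\sfM^2}p(y,\zeta)\Big)d\zeta\le N\cJ .
$$
So in the term containing $\beta(y)$ we may replace $V(x,\lambda)$ by $V(y,\lambda)$.

\emph{Step 2.} Take smooth cutoffs $\phi_1,\phi_2$ with values in $[0,1]$ and bounded derivatives. Let $\phi_1=1$ on $[0,1]$ and $\phi_1=0$ on $[2,\infty)$. Let $\phi_2=1$ on $\{\zeta^0\ge0,|\zeta'|\le1\}$ and $\phi_2=0$ outside $\{\zeta^0\ge-1,|\zeta'|\le2\}$. For $\eps>0$ set
$$
F(x,\zeta)=e^{-\zeta^0}V(x,\zeta)\cdot\Pi(\zeta')\beta(x)\,\phi_1\big(e^{\zeta^0}|\beta(x)|/\eps\big)\phi_2(\zeta).
$$
Where $\phi_1\ne1$ we have $e^{-\zeta^0}\le|\beta|/\eps$. Hence, up to an error $N\eps^{-1}E|\beta(x)|^2$, what remains to be estimated is $EI_\Gamma(F(x,\lambda)-F(y,\lambda))$.

Let $\chi_j(\zeta,v)=e^{-d\zeta^0}\chi(e^{-\zeta^0}v-j\zeta')$ for $j=0,1$. Since $x=y+e^{\lambda^0}\lambda'$,
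\begin{multline}\label{two}
F(x,\lambda)-F(y,\lambda)=\int\chi_0(\lambda,v)\big(F(x,\lambda)-F(x+v,\lambda)\big)\,dv\\
-\int\chi_1(\lambda,v)\big(F(y,\lambda)-F(y+v,\lambda)\big)\,dv .
\end{multline}
Put $F_j(x,\zeta,v)=\mathcal A_\zeta[\chi_j(\zeta,v)F(x,\zeta)]$. Then $\chi_jF=\sfk*F_j$, the convolution being in $\zeta$. With $R=e^{\zeta^0}$,
$$
|F_j(x,\zeta,v)|\le NR^{-d-1}|\beta(x)|\,I_{|\beta(x)|\le2\eps/R}\,I_{|v|\le3R}\,I_{R\ge1/e} .
$$
The expectation over $\Gamma$ of the first integral in \eqref{two} therefore equals
\begin{equation}\label{tri}
\iiint F_0(x,\zeta,v)\big(p(x,\zeta)-p(x-v,\zeta)\big)\,dx\,d\zeta\,dv .
\end{equation}

Let $\Delta=|\sqrt{p(x,\zeta)}-\sqrt{p(x-v,\zeta)}|$. On the support of $F_0$,
$$
R^{-1}|\beta|\,|p(x,\zeta)-p(x-v,\zeta)|\le R^{-1}|\beta|(2\sqrt p\,\Delta+\Delta^2)\le\eps^{-1}|\beta|^2p+3\eps R^{-2}\Delta^2 .
$$
By Lemma \ref{Lhaj}, $\int\Delta^2\,dx\le NR^2\cD(\sqrt{p(\cdot,\zeta)})$ for the relevant $v$ and $R$. Thus the absolute value of \eqref{tri} is at most $N\eps^{-1}E|\beta(x)|^2+N\eps\cJ$. The second integral in \eqref{two} is treated in the same way, with $F_1$ and $p^*$. It remains to optimize in $\eps$. \qed

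Now take $\theta\in(0,1)$ and $\kappa,\ell$ as in Lemma \ref{LQ}. Let $n=\lfloor T\rfloor-1$ and $t_k=t_0+k$ for $k\le n$. In the rest of this section the subscript $k$ refers to the time $t_k$, and $\eta_k=\eta_{t_k,t_{k+1}}(x_k)$. By Lemmas \ref{Losc}, \ref{Lov}, \ref{Lden}, \ref{LQ} and Chebyshev's inequality, we can choose $t_0\in(0,1)$ so that every $x_k$ has a density $\rho_k$ and
\begin{equation}\label{grid}
\sum_{k<n}Q_k\le3\theta\ell,\qquad\sum_{k<n}\mathsf B_k\le N\kappa\ell,\qquad\sum_{k<n}\big(E\eta_k^2+\cD(\sqrt{\rho_k})\big)\le N\ell .
\end{equation}
Since $x$ and $y$ share the kernel, there are Borel $\beta_k$ such that
\begin{equation}\label{beta}
E(z_{k+1}-z_k\mid\cF_k)=\beta_k(x_k)-\beta_k(y_k),\qquad E|\beta_k(x_k)|^2\le\mathsf B_k .
\end{equation}
Let $\lambda_k=\Lambda(z_k)$. If $|DU|+|D^2U|\le N$, then
\begin{equation}\label{tay}
|\lambda_{k+1}-\lambda_k|^2+\big|U(\lambda_{k+1})-U(\lambda_k)-DU(\lambda_k)\cdot D\Lambda(z_k)(z_{k+1}-z_k)\big|\le N\mathsf q_k .
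\end{equation}
For $|z_{k+1}-z_k|<\jb{z_k}/2$ this is Taylor's formula. Otherwise it follows from $|\lambda_{k+1}-\lambda_k|\le N\jb{z_k}+|z_{k+1}-z_k|/\jb{z_k}$.

Put $\tau=n\wedge\min\{k:|z_k|\ge e^{\ell/10}\}$ and $\Gamma_k=\{\tau>k\}$. Let $q_k$ and $\cJ_k$ be the objects of Lemma \ref{Lparts} for $(x_k,y_k,\Gamma_k)$.

\begin{lemma}\label{Lent}
We have $\sum_{k<n}\cJ_k\le N\ell$.
\end{lemma}

Proof. Regard $q_k=q_k(x_k,\cdot)$ as a random function of $\zeta$, and introduce
$$
\bar q_k=E\big(I_{\Gamma_k}\sfk(\cdot-\lambda_k)\mid x_{k+1}\big),\qquad\tilde q_k=E\big(I_{\Gamma_k}\sfk(\cdot-\lambda_{k+1})\mid x_{k+1}\big).
$$
We follow $S(q)=E\int q\ln q\,d\zeta$ along $q_k\to\bar q_k\to\tilde q_k\to q_{k+1}$. All its values are finite because $E|\lambda_k|<\infty$. Also $S(q_0)\le0$ and $S(q_n)=0$.

\emph{Step 1.} By the Markov property, conditioning on $(x_k,x_{k+1})$ instead of $x_k$ does not change $q_k$. In particular $\bar q_k=E(q_k\mid x_{k+1})$, and
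$$
S(q_k)-S(\bar q_k)=E\int\Big(q_k\ln\frac{q_k}{\bar q_k}-q_k+\bar q_k\Big)d\zeta\ge E\int(\sqrt{q_k}-\sqrt{\bar q_k})^2\,d\zeta=:\mathsf D_k .
$$
Apply Lemma \ref{Lov} to the $L_2(d\zeta)$-valued functions $f=\sqrt{q_k}$ and $\bar f=\sqrt{\bar q_k}$, and then \eqref{prod} with $\phi=\sqrt{\rho_k}$. This gives
\begin{equation}\label{JD}
\cJ_k\le N\big(\mathsf D_k+E\eta_k^2+\cD(\sqrt{\rho_k})\big).
\end{equation}

\emph{Step 2.} Let $U=\sfk*\ln\bar q_k$, which is well defined almost surely on $\Gamma_k$. Then
$$
S(\tilde q_k)-S(\bar q_k)=E\int\tilde q_k\ln\frac{\tilde q_k}{\bar q_k}\,d\zeta+EI_{\Gamma_k}\big(U(\lambda_{k+1})-U(\lambda_k)\big).
$$
Relative entropy is jointly convex, and for two translates of $\sfk$ it is at most the square of the shift. By \eqref{tay}, the first term is at most $NQ_k$, and the second is at most
$$
NQ_k+EI_{\Gamma_k}V[\bar q_k](\lambda_k)\cdot D\Lambda(z_k)(z_{k+1}-z_k).
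$$
By \eqref{stab} and conditioning on $(x_k,x_{k+1})$,
$$
EI_{\Gamma_k}\big|V[\bar q_k]-V[q_k]\big|^2(\lambda_k)\le N\mathsf D_k .
$$
So replacing $\bar q_k$ by $q_k$ costs $N\sqrt{Q_k\mathsf D_k}$. The factor in front of $z_{k+1}-z_k$ is then $\cF_k$-measurable, and \eqref{beta} and Lemma \ref{Lparts} apply. Thus
$$
S(\tilde q_k)-S(\bar q_k)\le N\big(Q_k+\sqrt{Q_k\mathsf D_k}+\sqrt{\mathsf B_k\cJ_k}\big).
$$

\emph{Step 3.} Let $\hat q_k=\tilde q_k-q_{k+1}=E(I_{\tau=k+1}\sfk(\cdot-\lambda_{k+1})\mid x_{k+1})$. The function $q\ln q$ is superadditive, and $-\hat q\ln\hat q\le\hat q\ln(n/\sfk)+\sfk/n$. Hence, by Lemma \ref{Losc},
$$
\sum_{k<n}\big(S(q_{k+1})-S(\tilde q_k)\big)\le-\sum_{k<n}S(\hat q_k)\le\ln n+N+NE|\lambda_\tau|\le N\ell .
$$

Adding the three steps we obtain
$$
\sum_{k<n}\mathsf D_k\le N\ell+N\sum_{k<n}\big(Q_k+\sqrt{Q_k\mathsf D_k}+\sqrt{\mathsf B_k\cJ_k}\big).
$$
Since $\mathsf D_k\le2$, the lemma follows from \eqref{JD}, \eqref{grid}, and Young's inequality. \qed

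\medskip
{\bf Proof of Theorem \ref{key}}. Use \eqref{tay} with $U(\lambda)=\lambda^0$, then \eqref{beta}, and Lemma \ref{Lparts} with $V=(1,0,\dots,0)$. Together with Lemma \ref{Lent} and \eqref{grid} this gives
$$
E\ln\jb{z_{t_\tau}}-E\ln\jb{z_{t_0}}\le N\sum_{k<n}\big(Q_k+\sqrt{\mathsf B_k\cJ_k}\big)\le N(\theta+\sqrt\kappa)\ell .
$$
By Lemma \ref{Losc}, $E\ln\jb{z_{t_0}}\le N+\ln\ell$. Hence
$$
P\big(\max_{k\le n}|z_k|\ge e^{\ell/10}\big)\le N\big(\theta+\sqrt\kappa+\ell^{-1}\ln(2\ell)\big).
$$

Cover $[0,T]$ by the intervals $[j,j+1]\subset[0,T]$ and $[T-1,T]$. Use Lemma \ref{Losc} for the parts coming from $A$, and the 20th moment for the martingale part. The probability that $z$ oscillates by more than $e^{\ell/10}$ on one of these intervals is then at most $N\ell e^{-\ell/5}+NTe^{-2\ell}$. Outside the two exceptional events, $\sup_{t\le T}|z_t|\le5e^{\ell/10}<e^{\ell/5}$ for large $\ell$. Since $N$ does not depend on $\theta$, the theorem is proved. \qed

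\section{Proof of Theorems \ref{T1}, \ref{T2}, \ref{T3}, and \ref{T4}}\label{S6}

In Theorems \ref{T1} and \ref{T2} it suffices to prove the assertion about pairs. Indeed, as in \cite{YW}, let $(x,w)$ and $(y,w)$ be copies of the given solution with $x_0=y_0$, conditionally independent given $(x_0,w)$. The conditional law of $y_{[0,s]}$ given $(x,w)$ depends only on $(x_0,w_{[0,s]})$. So, for functionals of $(x,w)$, conditioning on the past of $(x,y,w)$ is the same as conditioning on the past of $(x,w)$, and similarly for $(y,w)$. Thus $x,y$ form a pair in their joint filtration, with the same bounds on the defects. If they coincide, the conditional law of $x$ given $(x_0,w)$ is a point mass, and $x$ is strong.

We also note that $h^{-1/2}x_{ht}$ is a Markov solution with the same $\delta$. Its defect with lag $s$ on $[0,T/h]$ is $\cR'(s)=h^{-1}\cR(sh,T)$.

\medskip
{\bf Proof of Theorem \ref{T1}}. Every defect satisfies $\cR'(s)\le Ns^{-1}\int_{s/3}^{2s}\cR'(s')\,ds'$. For the part containing $\sigma$ this follows from monotonicity in $s$. For the part containing $A$, split the lag into $s'$ and $s-s'$ and average over $s'\in[s/3,2s/3]$. Hence
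\begin{equation}\label{sup}
\sup_{s\le2}s^{-3/4}\cR'(s)\le N\int_0^4s^{-7/4}\cR'(s)\,ds .
\end{equation}
With $\ell=\ln(T/h)$, the right side is $o(\ell)$ as $h\downarrow0$, by \eqref{main}.

Fix $\theta$. Partition $\bR^d$ into cubes of diameter $\sqrt h$ and condition on the cube containing $x_0$. Inequality \eqref{sup} holds under each conditional measure, and its right side is linear in the measure. By Chebyshev's inequality, the cubes for which \eqref{hyp} fails for one of the two solutions have total probability $o(1)$. Theorem \ref{key} now gives
$$
P\big(\sup_{t\le T}|x_t-y_t|\ge T^{1/5}h^{3/10}\big)\le\theta+o(1).
$$
Let $h\downarrow0$ and then $\theta\downarrow0$. \qed

\medskip
{\bf Proof of Theorem \ref{T2}}. Take $\kappa$ from Theorem \ref{key} with $\theta=1/2$. Put
$$
\ell_j=2^j,\quad h_j=e^{-\ell_j},\quad T_j=T_0\wedge\frac{\kappa_0\ell_j}{\psi(h_j)},\quad\tau_j=\inf\{t:|z_t|\ge\tfrac12h_j^{1/2}\}.
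$$
The integral of $(h\psi(h))^{-1}$ over $[h_{j+1},h_j]$ is at most $\ell_j/\psi(h_j)$, so $\sum_jT_j=\infty$. For large $j$ we have $3\le T_j/h_j\le e^{\ell_j}$. By \eqref{osg} and the definition of a gauge,
$$
h_j^{-1}\cR_t(sh_j,T_j)\le N_2\kappa_0\ell_js^{3/4},\qquad s\le2,
$$
with an absolute constant $N_2$. Choose $\kappa_0=\kappa/N_2$.

Apply Theorem \ref{key} from a time $t$ on, conditionally on any event of $\cF_t$ on which $x_t,y_t$ lie in a fixed ball of radius $h_j^{1/2}$. We get
$$
P\big(\sup_{s\le T_j}|z_{t+s}|\ge h_j^{3/10}\bigm|\cF_t\big)\le1/2\quad\text{on }\{|z_t|<h_j^{1/2}\}.
$$
This extends to stopping times with countably many values. Approximate $\tau_j$ from above by such times, and note that $h_j^{3/10}<\frac12h_{j-1}^{1/2}$ for large $j$. It follows that $P(\tau_{j-1}\le\tau_j+T_j\mid\cF_{\tau_j})\le1/2$ on $\{\tau_j<\infty\}$. Hence
$$
Ee^{-\tau_{j-1}}\le\tfrac12(1+e^{-T_j})Ee^{-\tau_j}.
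$$
The product of these factors is zero. So $\tau_j=\infty$ (a.s.) for all large $j$, and $z=0$. \qed

\medskip
{\bf Proof of Theorem \ref{T3}}. The example is a finite-dimensional version of the splitting of trajectories in the Kraichnan model (see \cite{LR}). Let $r(t)$ be strictly increasing on some interval $[0,t_*]$, with $r(0)=0$, and suppose that $e^2:=20rr'$ is bounded. Put $e=0$ after $t_*$. With independent $d$-dimensional Wiener processes $w^0,\dots,w^{2d}$ consider
$$
dx_t=dw^0_t+e(t)\sum_{i=1}^d\Big(\cos\frac{x^i_t}{r(t)}\,dw^i_t+\sin\frac{x^i_t}{r(t)}\,dw^{d+i}_t\Big).
$$
Here $a$ is $1+de^2(t)$ times the unit matrix. So every solution has independent Gaussian increments, is Markov, and has the same law.

Start two solutions at a time $s>0$, from the origin and from a point at distance $r(s)$. Up to the time $t_*$, the process $v_t=(x_t-y_t)/r(t)$ has the generator $(r'/r)\mathcal L$, where
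$$
\mathcal L=10\phi(v)\Delta-v\cdot D,\qquad\phi(v)=4\sum_i\sin^2(v^i/2).
$$
For $U=|v|^{-1/2}$ and $d\ge3$ we have $\Delta U\le-U/(4|v|^2)$. Also $\phi\ge4|v|^2/5$ in $B_1$. Hence $\mathcal LU\le2-U$ for all $v\ne0$. Then $r(t)(U(v_t)-2)$ is a local supermartingale bounded below, so $EU(v_t)\le2$.

Let $s\downarrow0$ along a weakly convergent subsequence. We get two solutions from the origin, with the same $w$, such that $E|x_t-y_t|^{-1/2}<\infty$ for $0<t\le t_*$. Pathwise uniqueness fails, and by \cite{Ch} there is no strong solution.

The conditional variance of $\sigma_t$ with lag $h$ is at most $Ne^2(1\wedge(h/r^2))$. For (i) take $r=\sqrt t$. For (ii) let $r^2$ be the positive solution of $(r^2)'=cr^2\psi(r^2)$ with $r(0)=0$, which exists because $\psi$ is not an Osgood gauge. Then $e^2=10cr^2\psi(r^2)$. The conditional variance is at most $Nc(r^2\wedge h)\psi(r^2)\le Nch\psi(h)$, and we take $c$ small. \qed

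\medskip
{\bf Proof of Theorem \ref{T4}}. \emph{Step 1: weak existence.} Let $x^n$ be the diffusions corresponding to mollifications $m^n$ of $m$, and let $M^n$ be their martingale parts. By \eqref{aron}, a subsequence of $(x^n,M^n)$ converges in law to some $(x,M)$. The convergence of the fundamental solutions shows that $x$ is Markov with density $p$ in the filtration of $(x,M)$. By \eqref{aron} again, $M$ is a martingale with $d\langle M\rangle_t=a(t,x_t)\,dt$. After adjoining an independent Wiener process we can write $M=\int\sigma(t,x_t)\,dw_t$. Put $A=x-x_0-M$.

\emph{Step 2: the defects.} Let $\Xi(t,x)$ be the average of $|\Delta_v\Theta(t,x)|^2$ over $|v|<\sqrt h$. If the bar denotes mollification in $x$ at the scale $\sqrt h$, then
$$
|\sigma-\bar\sigma|^2+|m-\bar m|^2+h|D\bar\sigma|^2+h|D\bar m|^2\le N\Xi .
$$
Suppose that $R\ge\sqrt h$ and that the density of $x_{t-h}$ is at most $C\varpi$, where $\varpi$ is a translate of $R^{-d}e^{-\jb{x/R}}$. By \eqref{aron}, the densities on $[t-h,t]$ are at most $NC\varpi$, and
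\begin{equation}\label{d1}
E|\sigma_t-\bar\sigma(t,x_{t-h})|^2\le NC\int\Xi(t,x)\varpi(x)\,dx .
\end{equation}

For smooth $m$ let $U$ solve $\partial_sU+\frac12D_i(m^{ij}D_jU)=-b$ on $[t-h,t]$, with $U(t,\cdot)=0$. By It\^o's formula,
$$
A_t-A_{t-h}=U(t-h,x_{t-h})+\int_{t-h}^tDU(s,x_s)\,dM_s .
$$
Write $2b^j=D_i(m-\bar m)^{ij}+D_i\bar m^{ij}$ and multiply the equation by $U\varpi$. Since $|D\varpi|\le\varpi/\sqrt h$,
$$
-\frac d{ds}\int|U|^2\varpi\,dx+\frac\delta2\int|DU|^2\varpi\,dx\le N\int(\Xi+h^{-1}|U|^2)\varpi\,dx .
$$
Gronwall's inequality now gives
\begin{equation}\label{d2}
E|A_t-A_{t-h}|^2\le NC\int_{t-h}^t\int\Xi\varpi\,dxds .
\end{equation}
We apply this to $m^n$, for which $\Xi$ is replaced by its mollification. The resulting bounds on the defects pass to the limit by Fatou's lemma. For the conditional ones, test against nonnegative bounded continuous functionals of the past.

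In case (ii) take $R=1$. The times $t\le h$ contribute $Nh$ to the defect, and \eqref{d1} and \eqref{d2} give \eqref{main}.

In case (i) restart the process at a time $s$. The times $t-s\le2h$ contribute $Nh$. For $R^2=2^ih$, $i\ge0$, and $2R^2\le t-s\le4R^2$, we can take $C=N$ and center $\varpi$ at $x_s$. By \eqref{mod}, these times contribute at most $Nh(\eps_0+R^2\psi(h))$. Summing over $i$ we get, for $T\le1$,
$$
\cR_s(h,T)\le Nh\big(1+\eps_0\ln(1/h)+T\psi(h)\big).
$$
If $N\eps_0<\kappa_0$, this is \eqref{osg} for small $h$, with the gauge $N\psi$.

In both cases $A$ has zero energy, and the solution is strong by Theorem \ref{T1} or \ref{T2}.

\emph{Step 3: uniqueness.} Put $b_h(s,x)=h^{-1}\int(y-x)p(s,x,s+h,y)\,dy$. For any solution, $b_h(s,x_s)=h^{-1}E(A_{s+h}-A_s\mid\cF_s)$. So the variables $b_h(s,x_s)-h^{-1}(A_{s+h}-A_s)$ are orthogonal at times more than $h$ apart. Zero energy then implies that
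$$
A_t=\lim_{h\downarrow0}\int_0^tb_h(s,x_s)\,ds
$$
in probability. Thus $A$ is the same functional of the path for all solutions with a given initial law, and they all satisfy the bounds of Step 2. The second assertions of Theorems \ref{T1} and \ref{T2} finish the proof. \qed

\end{document}
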